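\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Hc}{\mathcal{H}}

\title{\bf Unsplittable multiflows with small additive violation\\ on bounded genus graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every fractional multi-commodity flow in an undirected planar graph can be made unsplittable, in polynomial time, while exceeding each capacity by at most a polylogarithmic multiple of the largest demand. The demand pairs are arbitrary, there is no multiplicative loss, and the result extends to surfaces of bounded genus. Earlier guarantees of this kind required an outerplanar graph or special demand pairs. The proof uncrosses the flow paths together with the curves along which the surface is then cut, and combines a discrepancy argument with the Okamura--Seymour theorem.
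\end{abstract}

\section{Introduction}

In a multi-commodity flow, or \emph{multiflow}, several demands share the capacities of one network. If a demand may be spread over many paths, feasibility can be decided by linear programming. If each demand must take a single path, the flow is called \emph{unsplittable}, and some overload is in general unavoidable. One would like this overload to be a small multiple of the largest demand, however large the capacities are. This is known to be possible for a single source \cite{DGG}, for outerplanar graphs \cite{SS,AK}, and when the network together with the demand pairs is planar \cite{AKPS}. For planar networks with arbitrary demand pairs the question was open: to our knowledge, every known bound either grows with the capacities or is polynomial in the size of the graph. We prove a polylogarithmic bound, in the plane and on every fixed surface.

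Our starting point is the uncrossing of Huang, Mari, Mathieu and Vygen \cite{HMMV}. They exchange subpaths in a fractional solution until any two of its cycles cross at most once, and then round the solution using the topology of the resulting curves. We let some auxiliary curves of negligible weight take part in such an uncrossing. These curves adapt to the flow, and from them we assemble a balanced separator that breaks each flow path only a few times. After recursive cutting, a flow path consists of logarithmically many parts, each of which runs between boundary vertices of a disc. Inside a disc, feasibility is governed by a family of cuts of low discrepancy.

\subsection{Our results}

An instance consists of an undirected graph $G=(V,E)$ with $m\ge 2$ edges, capacities $u:E\to\mathbb{Q}_{\ge0}$, and \emph{commodities} $i=1,\dots,k$, each with terminals $s_i,t_i\in V$ and a demand $d_i>0$. We write $D=\max_i d_i$, and $\Pc_i$ for the set of $s_i$-$t_i$-paths. The instance is \emph{feasible} if the following system has a solution:
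\begin{equation}\label{eq:lp}
\sum_{P\in\Pc_i} f_{i,P}=d_i\quad (i=1,\dots,k),\qquad
f(e):=\sum_{i}\sum_{P\in\Pc_i:\,e\in P} f_{i,P}\le u(e)\quad (e\in E),\qquad f\ge 0 .
\end{equation}
An \emph{unsplittable routing} chooses one path $P_i\in\Pc_i$ for every $i$. Its \emph{load} on an edge $e$ is $\sum_{i:\,e\in P_i}d_i$. Only $G$ has to be embedded in what follows, and the surface need not be orientable.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given a feasible instance and an embedding of $G$ in a surface of Euler genus $g$, finds an unsplittable routing with load at most $u(e)+\beta D$ on every edge $e$, where
\[
\beta=O\big((g+1)(g+\log m)\log^5 m\big).
\]
In particular, $\beta=O(\log^6 m)$ if $G$ is planar.
\end{theorem}

The algorithm is outlined in Section~\ref{sec:overview}. It also handles problems in which only some of the demands can be served, and it loses nothing in the objective (Section~\ref{sec:cor}).

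\begin{corollary}\label{cor:max}
With $G$ and $\beta$ as in Theorem~\ref{thm:main}, the following can be done in polynomial time.
\begin{enumerate}
\item[(a)] Given profits $w_i\ge0$ and a multiflow that respects $u$ and sends $x_id_i$ units of commodity $i$, where $0\le x_i\le1$, find commodities of total profit at least $\sum_i w_ix_i$ and an unsplittable routing for them with load at most $u+\beta D$.
\item[(b)] Given integral demands, find an integral multiflow with load at most $u+\beta$ that sends at most $d_i$ units of commodity $i$, and whose value is at least that of every such fractional multiflow with load at most $u$.
\end{enumerate}
\end{corollary}

Part (b) concerns the maximum integral multiflow problem of \cite{HMMV}, but without any assumption on the demand pairs. If no violation is allowed, that problem has integrality gap $\Theta(k)$ even for planar $G$ \cite{GVY}.

In Section~\ref{sec:improved} we lower the exponent by using randomization.

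\begin{theorem}\label{thm:improved}
Theorem~\ref{thm:main} holds with $\beta=O((g+1)(g+\log m)\log^{3.5}m)$ for a randomized algorithm with polynomial expected running time. For planar graphs this is $O(\log^{4.5}m)$.
\end{theorem}

We do not reach a constant. Whether a violation of $O(D)$ suffices in planar graphs remains open. It would imply a constant-factor approximation for congestion minimization with unit demands in planar graphs, a question discussed in \cite{CSW}.

\subsection{Related Work}

{\bf General graphs.} Randomized rounding \cite{RT} gives load $u(e)+O(\sqrt{u(e)D\log m}+D\log m)$. Theorem~\ref{thm:main} improves on this for every fixed surface once $u(e)/D$ exceeds a polylogarithmic threshold. The rounding theorem of Karp et al.\ \cite{Karp} gives a violation of $D$ times the largest number of edges on a flow path, which can be polynomial in $m$. For a single source, Dinitz, Garg and Goemans \cite{DGG} obtained violation $D$.

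\medskip\noindent
{\bf Special planar instances.} On a cycle, violation $\frac32D$ suffices \cite{SSW}. For outerplanar graphs, Shapley and Shmoys \cite{SS} proved a logarithmic multiple of $D$. Alem\'an Espinosa and Kumar \cite{AK} lowered this to $\frac{18}{5}D$, and a further improvement is in \cite{AS}. Alem\'an Espinosa, Kumar, Poremba and Shepherd \cite{AKPS} obtained violation $2D$ when $G$ together with the demand pairs is planar, and showed that $\frac32D$ can be necessary there. For series-parallel graphs they achieve load $2u+7.2D$. Theorem~\ref{thm:main} removes the factor $2$ at the price of a polylogarithmic additive term. Chekuri, Naves, Poremba and Shepherd \cite{CNPS} round multiflows whose paths do not cross at all. In our setting crossings cannot be avoided.

\medskip\noindent
{\bf Flow-cut gaps.} Chekuri, Shepherd and Weibel \cite{CSW} studied the congestion needed for an integral routing when the cut condition holds. For fractional routings in planar graphs, this congestion was recently shown to be constant \cite{OAI}. We do not use that result, since a constant factor is more than we can afford to lose.

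\medskip\noindent
{\bf Tools from topology and discrepancy.} The exchange operation and the two-level potential in Lemma~\ref{lem:uncross} follow \cite{HMMV}. Our separators resemble the fundamental-cycle separators of Lipton and Tarjan \cite{LT} and the tree-cotree cut graphs of Eppstein \cite{Epp}, with uncrossed curves in place of a spanning tree. The rounding uses the method of Beck and Fiala \cite{BF}, applied to dyadic boxes as in Beck's bound for Tusn\'ady's problem \cite{Beck}.

\section{Preliminaries}

We scale so that $D=1$. We may assume that $G$ is connected and has no loops, and that its embedding is cellular \cite{MT}. Euler's formula then gives $g\le m$, and $G$ has at most $m+1$ faces. We fix
\[
c=\max\{4,\,2g+1\},\qquad L=\lceil\log_2(cm+1)\rceil=O(\log m).
\]

\noindent
{\bf Outer and inner faces.} Every connected embedded graph comes with one distinguished \emph{outer} face; for $G$ we choose it arbitrarily. The other faces are \emph{inner}. Vertices and edges incident with the outer face are called \emph{outer}. A graph embedded in the sphere is \emph{plane}. For an edge $e$ of a plane graph, let $\kappa(e)=1$ if $e$ is outer, and $\kappa(e)=4$ otherwise. A connected plane graph is \emph{small} if it has at most $m$ inner faces and $\sum_e\kappa(e)\le cm$. A small graph has at most $2^L$ vertices.

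\medskip\noindent
{\bf Copies and splittings.} A graph $H'$ lies \emph{over} $H$ if it comes with a map of its vertices and edges to those of $H$ that preserves incidence. The preimages of a vertex or edge are its \emph{copies}.

\begin{definition}
A \emph{splitting} of a path $P$ of $H$ is a sequence of paths in $H'$ whose images, taken in order, form a walk between the ends of $P$. The ends of these paths, other than the first end of the first path and the last end of the last path, are its \emph{joints}.
\end{definition}

The walk need not follow $P$, and a path may consist of a single vertex. If we replace each path of a splitting by another path with the same ends, we again get a splitting. For a multiset $\Pc$ of paths, $n_\Pc(e)$ denotes the number of its members that contain $e$.

\medskip\noindent
{\bf Demands on the outer face.} For a vertex set $S$, let $\delta(S)$ be the set of edges leaving $S$. We call $S$ \emph{central} if both $S$ and its complement are nonempty and induce connected subgraphs. It is standard that the cut condition needs to be checked only for central sets, so the theorem of Okamura and Seymour can be stated as follows.

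\begin{theorem}[\cite{OS}]\label{thm:os}
Consider an instance on a connected plane graph in which all terminals are outer. It is feasible if and only if, for every central set $S$, the total demand with exactly one terminal in $S$ is at most the capacity of $\delta(S)$.
\end{theorem}

\section{Overview}\label{sec:overview}

The algorithm has four steps, which are the subjects of Sections~\ref{sec:strands} to~\ref{sec:outer}.
\begin{enumerate}
\item Solve \eqref{eq:lp}, and replace the solution by polynomially many paths of equal weight, called \emph{strands} (Lemma~\ref{lem:strands}).
\item Uncross the strands with auxiliary curves, cut the surface along a few of these curves, and repeat. This yields a family $\Hc$ of plane graphs over $G$ and splits every strand into $O(g+L)$ paths between outer vertices (Lemma~\ref{lem:decomp}).
\item Choose one strand for each commodity, such that in every graph of $\Hc$ the ends of the chosen paths almost satisfy the cut condition (Lemma~\ref{lem:choose}).
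\item In each graph of $\Hc$, route these demands unsplittably (Lemma~\ref{lem:outer}). Concatenate the resulting paths.
\end{enumerate}
Step~3 retains only the ends of the chosen paths, because the paths themselves may overload edges heavily. All losses are additive. They are summed in Section~\ref{sec:proof}.

\section{Replacing a multiflow by strands (Step 1)}\label{sec:strands}

If \eqref{eq:lp} is feasible, a solution with polynomially many paths can be found in polynomial time from the edge formulation and flow decomposition.

\begin{lemma}\label{lem:strands}
Let $f$ be a multiflow with $p$ paths in its support and demands at most $1$, and let $\eta=1/(p+m)$. In time polynomial in $m$ and the size of the input, one can find a multiset $\Pc$ of paths, of which $N_i\ge d_i/\eta$ belong to commodity $i$, such that $\eta\, n_\Pc(e)\le f(e)+1$ for every edge $e$.
\end{lemma}

\begin{proof}
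Take $\lceil f_{i,P}/\eta\rceil$ copies of $P$ for commodity $i$. Then $N_i\ge d_i/\eta$ and $\eta\, n_\Pc(e)\le f(e)+p\eta\le f(e)+1$. There are at most $k/\eta+p$ paths in total.
\end{proof}

The members of $\Pc$ are the \emph{strands}. If commodity $i$ is spread evenly over its strands, each carries $d_i/N_i\le\eta$ units. So we can bound loads by counting strands, and we may exchange subpaths between strands of different commodities. Note also that $\eta m\le1$.

\section{Cutting the surface along uncrossed curves (Step 2)}\label{sec:cut}

A separator chosen in advance may be crossed many times by a single strand. In this section we construct the separator and reroute the strands at the same time.

\subsection{Uncrossing strands and spokes}

Let $H$ be a connected loopless graph with at least one edge, cellularly embedded with $\varphi$ inner faces, and let $\Pc$ be a multiset of paths in $H$. Let $\Sigma$ be the surface with an open disc removed from the outer face. In each inner face we choose a point, called a \emph{corner}. For each edge $e$ we draw its dual arc, the \emph{side} of $e$. An end of a side that lies in an inner face is the corner of that face. An end in the outer face is a point of $\partial\Sigma$ that is used by no other end. The sides cut $\Sigma$ into discs, called \emph{tiles}, one around each vertex. A vertex is outer if and only if its tile contains an arc of $\partial\Sigma$, and an edge is outer if and only if its side has an end on $\partial\Sigma$.

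We consider curves in general position. They avoid the corners, except possibly at an end, and they cross the sides transversally in distinct points. They meet each other and themselves only in finitely many transversal double points inside tiles. The tiles visited by a curve form a walk in $H$. We draw each member of $\Pc$ as a curve between interior points of its two end tiles, and call this curve a strand too. A \emph{spoke} is a curve from $\partial\Sigma$ to a corner.

\begin{lemma}\label{lem:uncross}
In polynomial time one can redraw the strands, keeping their ends, and draw one spoke to every corner, such that:
\begin{enumerate}
\item[(i)] every strand and every spoke is a simple curve that visits each tile at most once;
\item[(ii)] the side of each edge $e$ is crossed at most $n_\Pc(e)+\varphi$ times in total;
\item[(iii)] the spokes are pairwise disjoint and cross no side of an outer edge;
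\item[(iv)] every strand crosses every spoke at most once.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw the spokes along arbitrary paths of $H$. Then (ii) holds. Apply the following operations as long as possible, always taking the first one that applies.
\begin{enumerate}
\item[(A)] If a curve visits a tile twice, shortcut it inside this tile.
\item[(B)] If a spoke crosses the side of an outer edge, it enters a tile that contains an arc of $\partial\Sigma$. Let the spoke start in that tile instead.
\item[(C)] If a curve crosses itself, delete the loop.
\item[(D)] If two spokes cross at a point $x$, exchange their parts before $x$.
\item[(E)] If a strand and a spoke cross at two points $x$ and $y$, exchange their parts between $x$ and $y$.
\end{enumerate}
In (D) and (E), each of the four branches at $x$ becomes joined to a neighbouring branch, no longer to the opposite one. So the two curves can be pulled apart at $x$, and in (E) likewise at $y$. Every strand keeps its ends, every corner keeps a spoke, and no side gains a crossing. When no operation applies, (i)--(iv) hold.

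Let $\Phi_1$ be the number of crossings with sides, and $\Phi_2$ the number of double points. Operations (A) and (B) decrease $\Phi_1$. The other three do not increase $\Phi_1$ and decrease $\Phi_2$. At the start, and after each use of (A) or (B), we regard every tile as a round disc and redraw all passages through it as straight segments. Then $\Phi_2\le(\Phi_1+|\Pc|+\varphi)^2$. Hence the number of operations is polynomial.
\end{proof}

\subsection{Choosing the cut}

\begin{lemma}\label{lem:cut}
Let $H$, $\varphi$ and $\Pc$ be as above, let $\gamma$ be the Euler genus of the surface, and suppose that $\gamma\ge1$ or $\varphi\ge1$. Put $a=2\gamma$ if $\gamma\ge1$, and $a=3$ otherwise. In polynomial time one can find a graph $H'$ over $H$ whose components are plane graphs, and a splitting of every member of $\Pc$, such that:
\begin{enumerate}
\item[(a)] all joints, and all copies of outer vertices, are outer;
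\item[(b)] the splittings use the copies of an edge $e$ at most $n_\Pc(e)+\varphi$ times in total;
\item[(c)] an outer edge has one copy, which is outer; any other edge has one copy, or at most $a+1$ copies that are all outer;
\item[(d)] if $\gamma\ge1$, then $H'$ is connected, has at most $\varphi$ inner faces, and each splitting has at most $3\gamma+1$ paths;
\item[(e)] if $\gamma=0$, then $H'$ has at most three components, each with at most $\varphi/2$ inner faces, and each splitting has at most five paths.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:uncross}, and let $\Sigma_0$ arise from $\Sigma$ by cutting along all spokes. Then $\Sigma_0$ is homeomorphic to $\Sigma$, and the corners appear on its boundary circle, each once, in the cyclic order of their spokes. The spokes divide the sides into \emph{segments} and the tiles into \emph{cells}. Every cell is a disc, and every segment has both ends on $\partial\Sigma_0$. Therefore $\Sigma_0$ deformation retracts to the graph $K$ that has a vertex for each cell and an edge for each segment. So $K$ is connected and has Euler characteristic $1-\gamma$.

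We first choose a set $B$ of arcs inside cells, attached to $\partial\Sigma_0$ at no more than $a$ ends of segments.

\medskip\noindent
{\bf Case 1: $\gamma\ge1$.} Exactly $\gamma$ segments lie outside a spanning tree of $K$, and cutting $\Sigma_0$ along them leaves a disc. Push each of them slightly into an adjacent cell, keeping its ends, and let $B$ consist of the resulting arcs. They lie in at most $\gamma$ tiles.

\medskip\noindent
{\bf Case 2: $\gamma=0$.} Now $\Sigma_0$ is a disc and $K$ is a tree. Each segment divides $\partial\Sigma_0$ into two open arcs, one of which may be empty. If one of them contains more than $\varphi/2$ corners, direct the corresponding edge of $K$ towards it. Since $K$ is a tree, some cell $Q$ has no outgoing edge. The ends of the segments bounding $Q$ divide $\partial\Sigma_0$ into open arcs. Such an arc either lies behind a segment of $Q$ and contains at most $\varphi/2$ corners, or lies on the boundary of $Q$ and contains none.

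Let $X$ be an inclusionwise minimal nonempty set of these ends such that every arc of $\partial\Sigma_0\setminus X$ contains at most $\varphi/2$ corners. We claim that $|X|\le3$. Otherwise take two points of $X$ that are not consecutive. Deleting either of them creates an arc with more than $\varphi/2$ corners, and these two arcs are disjoint, which is impossible. Let $B$ be a star inside $Q$ whose leaves are the points of $X$. It lies in one tile. It cuts $\Sigma_0$ into $|X|$ discs, each containing one arc of $\partial\Sigma_0\setminus X$.

\medskip\noindent
{\bf Cutting.} Return to $\Sigma$. For each point of attachment of $B$ that lies on a spoke, add the initial part of that spoke up to this point. Call the result $Y$. It involves at most $a$ spokes. The graph $Y\cup\partial\Sigma$ arises from the union of $B$, $\partial\Sigma$ and all spokes by deleting pendant arcs. Hence its faces are open discs, and they correspond to the components of $\Sigma_0\setminus B$. In Case~1 there is one face. In Case~2 there are at most three, each with at most $\varphi/2$ corners in its interior.

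Let $H'$ have a vertex for each part into which $Y$ divides a tile, and an edge for each part into which $Y$ divides a side. Each face of $Y\cup\partial\Sigma$ contains one component of $H'$, which is thereby a plane graph. Every inner face of this component contains a corner that is not on $Y$. This gives the bounds on components and faces in (d) and (e). A vertex or edge of $H'$ is outer whenever its part touches $Y\cup\partial\Sigma$. If a tile or side is divided, all its parts touch $Y$. By (i) and (iii), a spoke crosses each side at most once, and never the side of an outer edge. This proves (c) and the claim on copies in (a).

By (iv), a strand meets $Y$ in at most $a$ tiles besides those that contain $B$. In each tile where it meets $Y$, delete its portion between the first and the last point on $Y$. By (i), what remains is a sequence of paths in $H'$, at most $3\gamma+1$ in Case~1 and at most five in Case~2. They form a splitting whose joints touch $Y$ and are therefore outer. Finally, (b) follows from (ii).
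\end{proof}

For $\gamma=0$, property (c) implies that
\begin{equation}\label{eq:kappa}
\sum_{e'\text{ copy of }e}\kappa(e')\le\kappa(e)\qquad\text{for every edge $e$ of $H$.}
\end{equation}
In particular, if $H$ is small, then so is every component of $H'$.

\subsection{Cutting recursively}

\begin{lemma}\label{lem:decomp}
Let $\Pc$ be a multiset of paths in $G$. In polynomial time one can find a family $\Hc$ of at most $3^{L+1}$ small plane graphs over $G$, arranged in levels $0,\dots,L$, and a splitting of every member of $\Pc$ into paths in these graphs, such that:
\begin{enumerate}
\item[(a)] both ends of every path are outer;
\item[(b)] each splitting has at most $3g+1$ paths on level $0$, and at most ten on each further level;
\item[(c)] on each level, the values $\kappa(e')$ of the copies $e'$ of an edge of $G$ sum to at most $c$;
\item[(d)] the splittings use the copies of an edge $e$ at most $n_\Pc(e)+m(1+cL)$ times in total.
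\end{enumerate}
\end{lemma}

\begin{proof}
If $g=0$, level $0$ consists of $G$ with the paths in $\Pc$. Otherwise it consists of the graph and the splittings obtained by applying Lemma~\ref{lem:cut} to $G$. An edge of $G$ then has one copy, or at most $2g+1$ outer copies, so (c) holds on level $0$.

Consider a graph $H$ on level $t$. Its paths with two outer ends stay in $H$. If there are others, then $H$ is not a tree, so it has an inner face. We then apply Lemma~\ref{lem:cut} to $H$ and these other paths, replace each of them by its splitting, and place the components of $H'$ on level $t+1$. A graph on level $t$ has at most $m/2^t$ inner faces. So the graphs on level $L$ are trees, and the process stops with (a) satisfied.

By Lemma~\ref{lem:cut}(a), joints are outer when they are created and remain outer. Hence only the first and the last path of a splitting can be split further. Each of these gives at most five paths on the next level, which proves (b). Property (c) follows from \eqref{eq:kappa}, and it shows that all graphs are small. Each application of Lemma~\ref{lem:cut} adds at most $m$ uses per edge of the graph being cut. This happens at most once for $G$ itself and, by (c), for at most $c$ copies of $e$ on each of the levels $0,\dots,L-1$. This proves (d).
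\end{proof}

\section{Choosing one strand for each commodity (Step 3)}\label{sec:choose}

Suppose that each commodity $i$ has a finite set $O_i$ of \emph{options} with probabilities $z_o\ge0$, where $\sum_{o\in O_i}z_o=1$, and that each option has a profit. A \emph{choice} is a $0/1$-vector $\hat z$ that selects one option for every commodity. The next lemma is a standard form of the Beck--Fiala argument \cite{BF,Karp}.

\begin{lemma}\label{lem:bf}
Let $A$ be a nonnegative matrix whose columns are indexed by the options and have sums at most $\Delta>0$. In polynomial time one can find a choice $\hat z$ with $\|A\hat z-Az\|_\infty\le2\Delta$ whose profit is at least that of $z$.
\end{lemma}

\begin{proof}
Call a variable \emph{floating} if it is neither $0$ nor $1$, and suppose that $F>0$ variables float. Call a row \emph{large} if its entries in the floating columns sum to more than $2\Delta$. There are fewer than $F/2$ large rows. A commodity with a floating variable has at least two, so there are at most $F/2$ such commodities. Hence some nonzero change of the floating variables preserves all large rows and all sums $\sum_{o\in O_i}z_o$. Choose its sign so that the profit does not decrease, and move until another variable becomes $0$ or $1$. Repeat until no variable floats. A row keeps its value while it is large, and it changes by at most $2\Delta$ afterwards.
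\end{proof}

Now let $\Hc$ be a family of small plane graphs. Suppose that each option is a list of at most $r$ paths, where $r\ge1$, and that each path joins two outer vertices of a graph in $\Hc$. For an edge $e$ of one of these graphs, let $\ell(e)$ be an upper bound on its expected load, that is, on
\[
\sum_i d_i\sum_{o\in O_i}z_o\cdot(\text{number of paths of $o$ that contain $e$}).
\]
A choice defines an \emph{induced instance} on each $H\in\Hc$: every path in $H$ of the option selected for $i$ contributes a demand of $d_i$ between its two ends.

\begin{lemma}\label{lem:choose}
In polynomial time one can find a choice, with profit at least that of $z$, such that every induced instance is feasible for the capacities $\ell+64rL^4$.
\end{lemma}

\begin{proof}
Number the outer vertices of each $H\in\Hc$ by $1,2,\dots$ in the order of their first appearance along the outer face. All numbers lie in $[1,2^L]$. Represent a path whose ends have numbers $x<y$ by the point $(x,y)$, and ignore paths that consist of one vertex.

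A \emph{dyadic interval} is a set $\{j2^t+1,\dots,(j+1)2^t\}\subseteq[1,2^L]$, and a \emph{dyadic box} is a product of two dyadic intervals. Every point lies in $(L+1)^2$ dyadic boxes. Every interval is a disjoint union of at most $2L$ dyadic intervals. Let $A$ have a row for each pair consisting of a graph $H\in\Hc$ and a dyadic box. Its entry in column $o\in O_i$ is $d_i$ times the number of paths of $o$ in $H$ whose points lie in the box. The column sums are at most $\Delta=r(L+1)^2$. Let $\hat z$ be given by Lemma~\ref{lem:bf}.

Consider a central set $S$ of some $H\in\Hc$. Both $S$ and its complement are connected, so by planarity their outer vertices cannot alternate along the outer face. Hence for one of the two sets, the numbers of its outer vertices form an interval $[p,q]$, possibly empty. A path has exactly one end in $S$ if and only if its point lies in
\begin{equation}\label{eq:boxes}
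\big([1,p-1]\times[p,q]\big)\;\cup\;\big([p,q]\times[q+1,2^L]\big).
\end{equation}
This set is a disjoint union of at most $8L^2$ dyadic boxes. Every such path contains an edge of $\delta(S)$, so the corresponding entries of $Az$ sum to at most $\ell(\delta(S))$. The induced demand across $\delta(S)$ is the sum of the same entries of $A\hat z$. It is therefore at most
\[
\ell(\delta(S))+8L^2\cdot2r(L+1)^2\;\le\;\ell(\delta(S))+64rL^4 .
\]
Since $H$ is connected, $\delta(S)$ contains an edge. So the capacities $\ell+64rL^4$ satisfy the condition of Theorem~\ref{thm:os}.
\end{proof}

\section{Demands on the outer face: routing unsplittably (Step 4)}\label{sec:outer}

The induced instances are feasible, but so far only fractionally. Since their terminals are outer, we can alternate between one cut and one choice. Put $\alpha=2+320L^4$.

\begin{lemma}\label{lem:outer}
Consider an instance on a small plane graph $H$ with outer terminals and demands at most $1$ that is feasible for capacities $\ell$. In polynomial time one can find an unsplittable routing with load at most $\ell(e)+\kappa(e)\alpha L$ on every edge $e$.
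\end{lemma}

\begin{proof}
We show by induction on $h$ that load $\ell(e)+\kappa(e)\alpha h$ can be achieved if $H$ has fewer than $2^h$ inner faces. This suffices because $m<2^L$. If $H$ has no inner face, it is a tree, and the only routing has load at most $\ell$.

Otherwise compute a fractional multiflow, replace it by strands using Lemma~\ref{lem:strands}, and apply Lemma~\ref{lem:cut}. By part (a) of that lemma, all paths of the splittings have outer ends. For an edge $e'$ of $H'$, let $\ell'(e')$ be $\eta$ times the number of these paths that contain $e'$. By part (b) and $\eta m\le1$,
\[
\sum_{e'\text{ copy of }e}\ell'(e')\;\le\;\ell(e)+2 .
\]
Let the options of commodity $i$ be the splittings of its strands, each with probability $1/N_i$. As $d_i/N_i\le\eta$, the function $\ell'$ bounds the expected load. Lemma~\ref{lem:choose} with $r=5$ yields induced instances on the components of $H'$ that are feasible for $\ell'+320L^4$. These components are small and have fewer than $2^{h-1}$ inner faces, so we can route the induced instances by induction.

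For each commodity, the new paths concatenate to a walk in $H$ between its terminals, and we keep a path contained in this walk. By \eqref{eq:kappa}, the load on $e$ is at most
\[
\sum_{e'\text{ copy of }e}\big(\ell'(e')+320L^4+\kappa(e')\alpha(h-1)\big)
\;\le\;\ell(e)+2+\kappa(e)\big(320L^4+\alpha(h-1)\big)\;\le\;\ell(e)+\kappa(e)\alpha h .
\]

The recursion has depth at most $L=O(\log m)$. Each call makes at most three further calls, and multiplies the number of commodities by at most five. The new capacities have the form $\eta j+320L^4$ with a polynomially bounded integer $j$, and the demand values do not change. So the running time is polynomial.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Solve \eqref{eq:lp}, and apply Lemmas~\ref{lem:strands} and~\ref{lem:decomp}. For an edge $e'$ of a graph in $\Hc$, let $\ell(e')$ be $\eta$ times the number of paths in the splittings that contain $e'$. By Lemma~\ref{lem:decomp}(d) and $\eta m\le1$, every edge $e$ of $G$ satisfies
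\[
\sum_{e'\text{ copy of }e}\ell(e')\;\le\;u(e)+2+cL .
\]
Let the options of commodity $i$ be the splittings of its strands, each with probability $1/N_i$. Then $\ell$ bounds the expected load. By Lemma~\ref{lem:decomp}(a) and (b), we can apply Lemma~\ref{lem:choose} with $r=3g+1+10L$. We route every induced instance by Lemma~\ref{lem:outer}. The load on $e'$ is then at most $\ell(e')+64rL^4+\kappa(e')\alpha L$.

For each commodity $i$, the new paths concatenate to an $s_i$-$t_i$-walk in $G$, and we output a path contained in it. By Lemma~\ref{lem:decomp}(c), the values $\kappa(e')\ge1$ of all copies of $e$ sum to at most $c(L+1)$. Hence the load on $e$ is at most
\begin{equation}\label{eq:total}
u(e)+2+cL+c(L+1)\big(64rL^4+\alpha L\big)\;=\;u(e)+O\big((g+1)(g+L)L^5\big).
\end{equation}
Every step takes polynomial time, since $|\Hc|\le3^{L+1}$ is polynomial in $m$. This proves Theorem~\ref{thm:main}. \qed

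\section{Proof of Corollary~\ref{cor:max}}\label{sec:cor}

For (a), discard the commodities with $x_i=0$ and apply Lemma~\ref{lem:strands} to the given multiflow, so that $N_i\ge x_id_i/\eta$. Continue as in Section~\ref{sec:proof}, with different options. Each strand of commodity $i$ now has probability $x_i/N_i$ and profit $w_i$. One further option, the empty list, has probability $1-x_i$ and profit $0$. A strand still carries at most $\eta$ units in expectation, so \eqref{eq:total} remains valid. By Lemma~\ref{lem:choose}, the commodities for which a strand is chosen have total profit at least $\sum_iw_ix_i$.

For (b), compute a maximum fractional multiflow $f$ with polynomially many paths, and send $\lfloor f_{i,P}\rfloor$ units along each path. Let $\rho_i$ be the remaining amount of commodity $i$. Divide it among $\lceil\rho_i\rceil$ new commodities with demand $1$ and profit $1$, giving each at most one unit. Apply (a) to these commodities, with the residual capacities. The total value is at least that of $f$, and the load is at most $u+\beta$. Commodity $i$ receives at most $\lceil\sum_Pf_{i,P}\rceil\le d_i$ units. \qed

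\section{An improved bound (Proof of Theorem~\ref{thm:improved})}\label{sec:improved}

Lemma~\ref{lem:choose} adds up the errors of $O(L^2)$ boxes as if they all had the same sign. The Gram--Schmidt walk of Bansal, Dadush, Garg and Lovett avoids this loss.

\begin{theorem}[\cite{BDGL}]\label{thm:gs}
There are a constant $C>0$ and a randomized polynomial-time algorithm that, given vectors $v_1,\dots,v_n$ of Euclidean norm at most $1$, outputs signs $\sigma_j\in\{-1,1\}$ such that, for every unit vector $\theta$ and every $\lambda\ge0$,
\[
\Pr\Big[\,\big|\big\langle\theta,\textstyle\sum_j\sigma_jv_j\big\rangle\big|>\lambda\Big]\le2e^{-\lambda^2/C}.
\]
\end{theorem}

\begin{lemma}\label{lem:choose2}
In the setting of Lemma~\ref{lem:choose}, suppose that $|\Hc|\le3^{L+1}$. Let $R\ge1$ be such that every option satisfies $\sum_{H\in\Hc}r_H^2\le R^2$, where $r_H$ is the number of its paths in $H$. Then, in expected polynomial time, one can find a choice such that every induced instance is feasible for the capacities $\ell+O(RL^{2.5})$.
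\end{lemma}

\begin{proof}
Let $A$ be the matrix in the proof of Lemma~\ref{lem:choose}. Its columns $A_o$ have Euclidean norm at most $R(L+1)$. For each graph of $\Hc$ and each set \eqref{eq:boxes}, let $\theta$ be the $0/1$-vector of the boxes into which we divided this set. There are $2^{O(L)}$ such vectors, each of norm at most $\sqrt8\,L$. As before, it suffices to find a choice with $\langle\theta,A\hat z-Az\rangle=O(RL^{2.5})$ for all of them.

We use repeated halving, as in \cite{LSV}. Let $2^t$ be the least power of two that is at least $r$ times the total number of options. Give each commodity a list of $2^t$ options, in which the multiplicity of $o$ differs from $2^tz_o$ by less than $1$, and give each entry the weight $2^{-t}$. This changes each $\langle\theta,Az\rangle$ by at most $1$.

Suppose that all lists have length $2^j$, where $j\ge1$. Pair up the entries within each list. Keeping one entry from each pair $(o,o')$ and doubling its weight changes $Az$ by $\sum\pm2^{-j}(A_o-A_{o'})$. These vectors have norm at most $2^{1-j}R(L+1)$. Apply Theorem~\ref{thm:gs} to them after scaling, with $\lambda$ a sufficiently large multiple of $\sqrt L$. By a union bound, with probability at least $\frac12$ every $\langle\theta,Az\rangle$ changes by $O(2^{-j}RL^{2.5})$. We check this, and repeat if it fails. After $t$ rounds each list has a single entry, and the errors form a geometric series with sum $O(RL^{2.5})$.
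\end{proof}

We now use Lemma~\ref{lem:choose2} in place of Lemma~\ref{lem:choose}. In the proof of Lemma~\ref{lem:outer} we may take $R=5$, so that lemma holds with $\alpha=O(L^{2.5})$. In Section~\ref{sec:proof}, Lemma~\ref{lem:decomp}(b) allows $R^2=(3g+1)^2+100L$. The violation in \eqref{eq:total} becomes
\[
2+cL+c(L+1)\cdot O\big((g+\sqrt L)L^{2.5}+L^{3.5}\big)\;=\;O\big((g+1)(g+L)L^{3.5}\big).
\]
This proves Theorem~\ref{thm:improved}. \qed

\end{document}
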